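\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{teo}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}
\title{On a Problem of Kallin Concerning Unions of Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine when a random union of small disjoint balls in $\C^2$ is polynomially convex. For $N$ balls of radius $r$ scattered in the unit ball, the transition occurs at $Nr^3=\frac3{16}\log N$. Below this value the union is polynomially convex, and above it the hull fills the unit ball up to a layer of width $O(r)$. In $\C^n$ the transition occurs when $Nr^{n+1}$ is of order $(\log N)^{n-1}$.
\end{abstract}

\section{Introduction}

In \cite{Ka} Kallin proved that a union of three disjoint closed balls is polynomially convex. Her work left the following question:

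\medskip
{\it Which finite unions of pairwise disjoint closed balls in $\C^n$ are polynomially convex? Are they all?}
\medskip

Such a union is polynomially convex when the centers are real \cite{Kh} (see also \cite{Go}), and it is always rationally convex \cite{Ne}. Its interior is a Stein open set which meets each complex line in disjoint discs. It therefore satisfies the condition that Bremermann \cite{Br} proposed as a test for the Runge property. Joi\c ta \cite{Jo} showed that this test is insufficient in general, using a family of domains along which the polynomial hull jumps. We will show that the hull also jumps for typical unions of balls, and we will locate the jump exactly.

Fix $n\ge2$ and $\theta>0$. Choose $N$ points independently and uniformly in the unit ball $\B\subset\C^n$, and define $r$ by
$$Nr^{n+1}=\theta\,(\log N)^{n-1}.$$
Let $K$ be the union of the closed balls of radius $r$ about these points. Call a point, or its ball, {\it isolated} if no other point is within distance $r^{4/5}$, and let $K'$ be the union of the isolated balls. These balls are pairwise disjoint, and the expected proportion of discarded balls is at most $Nr^{8n/5}\to0$. All assertions below hold with probability tending to $1$ as $N\to\infty$.

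\begin{teo} Let $n=2$.

{\rm(a)} If $\theta<3/16$, then $K'$ is polynomially convex. Moreover, each connected component of $\widehat K$ contains at most $k$ balls, where $k$ depends only on the dimension.

{\rm(b)} If $\theta>3/16$, then the polynomial hull of $K'$ contains the ball $\{|\zeta|\le1-Cr\}$, where $C$ does not depend on $N$.
\end{teo}

\begin{teo} For each $n\ge2$ there are $0<\theta_0<\theta_1$ such that the conclusions of {\rm(a)} hold for $\theta<\theta_0$ and the conclusion of {\rm(b)} holds for $\theta>\theta_1$.
\end{teo}

In particular, not all finite unions of disjoint balls are polynomially convex. In $\C^2$ the interior of $K'$ is Runge for $\theta<3/16$ and, as the proof shows, is not Runge for $\theta>3/16$. We do not settle the case of four balls, nor do we find the exact constant for $n\ge3$.

The idea is to magnify a neighborhood of a point of a sphere by $r^{-1}$ in the complex normal direction and by $r^{-1/2}$ in the complex tangential direction. The balls become thin needles. Each needle contributes a logarithmic term to the height of the hull, with a weight given by the harmonic measure of a circular segment. At $\theta=3/16$ these terms balance the Levi curvature of the unit sphere. First we draw some consequences of the local maximum principle. Next we compute the weights and bound the fluctuations of the random points. Finally we prove both halves of Theorem 1 by examining an extremal point.

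Thin sets with large hulls were constructed by Vitushkin \cite{Vi} and J\"oricke \cite{Jr}. The summation of the capacities of many small obstacles is familiar from perforated domains \cite{CM}, and our use of correctors at an extremal point is modelled on \cite{Ev}.

\section{The Threshold}

The proof has six steps. The first two are valid in every dimension. Put $d=n-1$ and $\ell=\frac12\log(1/r)$. The symbol $o(1)$ refers to $N\to\infty$ with all constants fixed.

\step1 A {\it frame} consists of a point $q$ with $|q|\le2$ and a unitary matrix $U$. It defines coordinates $(Z,W)\in\C^d\times\C$ by $\zeta=q+U(\sqrt r\,Z,rW)$. A ball of radius $r$ becomes
$$e^{2\ell}|Z-Z_j|^2+|W-W_j|^2\le1.$$
Fix an $r^2$-dense family of at most $e^{A\ell}/N$ frames, where the positive integer $A$ depends only on $n$. Replacing a frame by the nearest one in the family changes the coordinates by $O(r)$ on bounded sets.

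We replace our points by a Poisson process in $\C^n$ of intensity $N/\operatorname{vol}\B$, in which only the points of $\B$ carry balls. The original model is recovered by conditioning on an event of probability of order $N^{-1/2}$. Hence a property which fails in a given frame with probability $O(e^{-A\ell})$ may be assumed in all frames of the family. In a frame the intensity is $(\lambda+o(1))\ell^d$, with $\lambda$ proportional to $\theta$. For $n=2$ we have $\log N\sim6\ell$, so $\lambda=12\theta/\pi^2$.

Let $M$ be a large integer and $L=M^4$. The {\it box} is the set where the real coordinates of $Z$ are at most $2M$, and those of $W$ at most $4L$, in absolute value. We denote by $(Z_j,W_j)$ the points of the process in the box. With $k=2A+1$ we may assume that
\begin{equation}\label{cluster}
\text{no ball of radius $e^{-\ell/4}$ in $\C^d$ contains more than $k$ of the $Z_j$,}
\end{equation}
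since this fails with probability $O(\ell^{d(k+1)}e^{-kd\ell/2})$. Put
$$\mathcal Q=\{|Z|\le M,\ |W-L|\le2L\},\qquad h(W)=L\log\frac L{|W-L|}.$$
Note that $h(W)\le a+1$ whenever $\re W\le a$ and $|a|\le M^2$.

\step2 Let $K_0$ be $K$ or $K'$. We use Rossi's local maximum principle in its plurisubharmonic form (\cite{Ro}, \cite{Sl}). Let $Y\subset\widehat K_0$ be compact, and let $Y_0$ consist of the points of $Y$ that lie in $K_0$ or in the boundary of $Y$ relative to $\widehat K_0$. Then an upper semicontinuous function on $Y$ which is plurisubharmonic near $Y\setminus Y_0$ attains its maximum on $Y_0$.

In particular, every nonempty open and closed subset of $\widehat K_0$ contains a ball. So $\widehat K_0$ has finitely many components, and each is the hull of the balls it contains. For (a) it suffices to show that a component contains at most $k$ balls. Indeed, any $k$ isolated balls are mapped to disjoint discs by a suitable linear form, so their union is polynomially convex by Kallin's separation lemma \cite{Ka}.

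Suppose, then, that a component $X$ contains more than $k$ balls. Choose $p\in X\cap K_0$ maximizing $|\zeta|$ on $X$. Take the frame of the family nearest to one with origin $p$ and $W$-axis in the direction of $p$. Since $|p|\le1+r$, in the box we have
\begin{equation}\label{top}
\re W\le-\tfrac12|Z|^2+o(1)\quad\text{on }X.
\end{equation}

Let $S\subset\C^d$ be a closed ball and $V$ an open disc about $L$ of radius at least $L/2$, with $S\times V$ at distance at least $1$ from the complement of the box. Assume that $X$ misses $\partial S\times V$ and that at most $k$ balls of $X$ meet $S\times V$. For a plurisubharmonic function $\varphi$ put
$$R_\varphi(W)=\max\{\varphi(Z):Z\in S,\ (Z,W)\in X\},\qquad\max\emptyset=-\infty.$$
Apply the local maximum principle to $\varphi(Z)$ plus the real part of a polynomial in $W$, over closed discs in $V$. It shows that $R_\varphi$ is subharmonic (possibly $\equiv-\infty$) off the projections of those balls. It also shows that $\max(R_\varphi,c)$ is subharmonic on $V$ if $\varphi\le c$ on those balls.

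Cover the projections by disjoint closed discs whose radii have sum at most the number of balls. The complement of these discs in $V$ is connected, and by (\ref{top}) we have $R_0=-\infty$ on an open part of it. Therefore
\begin{equation}\label{proj}
X\cap(S\times V)\text{ projects into these discs.}
\end{equation}

Now let $(Z_1,W_1)$ be the center of a ball of $X$ meeting $\mathcal Q$. Let $e^{-\ell}<a\le1$ be such that at most $k$ of the $Z_j$ satisfy $|Z_j-Z_1|\le2a$. We claim that $X$ contains a point $(Z',W')$ with
\begin{equation}\label{comp}
|Z'-Z_1|=a,\qquad|W'-L|<|W_1-L|+3k.
\end{equation}
Otherwise (\ref{proj}) applies to the corresponding $S$ and $V$. The part of $X\cap(S\times V)$ over the disc containing $W_1$ is then open and closed in $X$, and it contains at most $k$ balls. This is a contradiction.

Note that $h(W')\ge h-5k$ on the ball. By (\ref{cluster}) we can choose $a\le3ke^{-\ell/2}$ so that $|Z'-Z_j|\ge e^{-\ell/2}$ for all $j$. With this choice we call $(Z',W')$ a {\it companion} of the ball.

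\step3 For the rest of this section $n=2$. For $|c|<1$ define $\alpha\in(0,\pi)$ by $\cos\alpha=-\re c$, and put
$$F(c)=\frac{\alpha\,(1-|c|^2)}{2\sin\alpha}.$$
Extended by zero, $F$ is continuous on $\C$, and
$$\int F=\frac23\int_0^\pi\alpha\sin^3\alpha\,d\alpha=\frac{4\pi}9,\qquad\text{so that}\qquad\pi\lambda\int F=\frac{16\,\theta}3 .$$

Write $D(c,\varrho)$ for a disc and put $F_\varrho(c)=\varrho F(c/\varrho)$. For $|c|<\varrho$, let $\omega$ be the harmonic measure of the circular arc in $D(c,\varrho)\cap\{\re W>0\}$. For $\varrho=1$ it equals $(\pi-\beta)/\alpha$, where $\beta$ is the angle under which the chord is seen from $W$. Differentiating and rescaling, we find
\begin{equation}\label{flux}
\re W/\omega(W)\longrightarrow F_\varrho(c)\quad\text{as }W\to0.
\end{equation}
Harmonic measure in a domain bounded by two circular arcs is again an affine function of this angle. So (\ref{flux}) persists if the imaginary axis is replaced by circles converging to it, and $\re W$ by the distance to the circle. The convergence is uniform for $c$ in compact subsets of $D(0,\varrho)$.

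Choose $\varrho$, numbers $\kappa_1,\kappa_2$, and a continuous function $f\ge0$ with compact support, as follows.
\begin{itemize}
\item If $\theta>3/16$: $\varrho<1$, $f<F_\varrho$ on the support of $f$, and $1<\kappa_1<\kappa_2<\pi\lambda\int f$.
\item If $\theta<3/16$: $\varrho>1$, $f>F_\varrho$ on $\overline D(0,\varrho)$, and $\pi\lambda\int f<\kappa_2<\kappa_1<1$.
\end{itemize}

Divide the box into {\it cells}, each the product of a $Z$-square of side $(B+o(1))/\sqrt\ell$ and a $W$-square of side $\eta$. Let $\mu\sim\lambda B^2\eta^2$ be the mean number of points in a cell. Call a $Z$-square $Q$ {\it spoilt} if some $Z_j\in Q$ lies within $\ell^{-2}$ of $\partial Q$ or of another $Z_i$, or belongs to a point that is not isolated. This event depends only on the process in $Q\times\C$, and its probability is $o(1)$. Call a cell {\it bad} if its $Z$-square is spoilt or if its number $\xi$ of points satisfies $|\xi-\mu|>\eta\mu$. Points in bad cells are {\it exceptional}, and the others are {\it regular}. Let $E$ be the union of the $Z$-squares of the bad cells.

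Given $|W_*|\le3L$ and $|\nu|=1$, put $f_j=f((W_j-W_*)/\nu)$. If $\eta$ is small, comparison with Riemann sums gives, for a $Z$-square $Q$,
\begin{equation}\label{sum}
\frac\pi\ell\sum_{\text{reg},\ Z_j\in Q}f_j\quad
\begin{cases}\ge\kappa_2\operatorname{area}Q&\text{if }\theta>3/16\text{ and }Q\not\subset E,\\
\le\kappa_2\operatorname{area}Q&\text{if }\theta<3/16.\end{cases}
\end{equation}

We claim that for $B$ large we may assume, with $A_1$ independent of $M$, that
\begin{equation}\label{bad}
\text{there are at most $A_1\ell$ exceptional points, and }\operatorname{area}E\le A_1.
\end{equation}
Indeed, Chernoff's bound gives $c=c(\eta)>0$ such that $\E[e^{c(\mu+\xi)};|\xi-\mu|>\eta\mu]\le e^{-c\mu}$ for large $\mu$. Let $\Xi_Q$ be the sum of $\mu+\xi$ over the bad cells above $Q$. These variables are independent, and
$$\E e^{c\,\Xi_Q}\le(1+e^{-c\mu})^{(8L/\eta)^2}+o(1).$$
For $B$ large this is at most $2$, and there are at most $\ell$ squares $Q$. Hence $\sum\Xi_Q\le(A+1)\ell/c$ except with probability $e^{-A\ell}$, which proves (\ref{bad}).

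We will use discs $D=D(Z_*,\rho)$ of fixed radius $\rho\le1$. The box contains $O(\ell)$ points, so after changing $\rho$ by $o(1)$ we may always assume that $\partial D$ is at distance at least $\ell^{-2}$ from every $Z_j$. Let $G_j\ge0$ be the Green function of $D$ with pole $Z_j$, and put $G_j=0$ if $Z_j\notin D$. For $Z_j\in D$ the function $G_j+\log|Z-Z_j|$ is $O(\log\ell)$ and its gradient is $O(\ell^2)$.

Put $\tau=\ell^{-3}$. Each square contains a bounded number of regular points, so comparison with an integral gives
\begin{equation}\label{green}
\frac1\ell\sum_{\text{reg},\ |Z-Z_j|\ge\tau}G_j(Z)\le C\rho^2\qquad(Z\in\overline D).
\end{equation}
The constants are chosen in the order $\eta,M,B,\delta,\rho$, where $\delta$ appears in the next step, and $N$ is taken large last. The letter $C$ denotes constants independent of $\delta$, $\rho$ and $N$.

\step4 Both parts of the proof end in the following situation. The set $X$ is either the component of Step 2 or a complex curve. We have a function $u=h(W)+\Phi(Z)$ and a point $(Z_*,W_*)\in X$, at which $u=u_*$, such that
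\begin{equation}\label{inside}
|Z_*|\le M/2,\qquad|W_*-L|=L\,(1+O(M^{-2})).
\end{equation}
On $\overline D$ we have $\Phi-\Phi(Z_*)=\re T+t$, where $T$ is holomorphic, $T(Z_*)=0$ and $|T|\le C\sqrt\rho$. For $0<\delta\le1/8$ put
$$Y=X\cap\big(\overline D\times\overline D(W_*,\delta)\big),\qquad g=L\log\frac{W_*-L}{W-L}+T,\qquad x=\re g.$$
Then $u-u_*=x+t$. For small $\rho$ we have $|g|\le2\delta$ on $Y$, and $|g|\ge\delta/2$ where $|W-W_*|=\delta$.

Let $s(Z)$ be upper semicontinuous on $Y$ and subharmonic near the points of $Y$ over $D$. Assume that
$$\left.\begin{array}{l}
\text{either $s\le C\rho^2$ on $Y$ or $s\ge-C\rho^2$ on $Y$,}\\
x+s\le C\rho^2\text{ on }Y,\\
x+s\le0\text{ at the points of $Y$ over $\partial D$ or in a ball of $X$.}
\end{array}\right\}(*)$$
We claim that $s(Z_*)\le16C\delta\rho^2$.

Indeed, $\re g^2\le4\delta|x|-|g|^2$. Taking the sign $+$ in the first alternative and $-$ in the second, we get
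$$x+\re g^2+(1\pm4\delta)s\le(x+s)+4\delta|x+s|+8C\delta\rho^2-|g|^2.$$
The right side is negative where $|W-W_*|=\delta$, if $\rho$ is small. It is at most $8C\delta\rho^2$ over $\partial D$ and on the balls. The left side is plurisubharmonic and equals $(1\pm4\delta)s(Z_*)$ at $(Z_*,W_*)$. The maximum principle proves the claim.

\step5 We now prove (b). Let $K''$ be obtained from $K'$ by multiplying the radii by $(1+\varrho)/2$. Put $R=1-Cr$, with $C$ so large that the boxes used below lie in $\B$. Suppose that the hull of $K''$ does not contain $\{|\zeta|\le R\}$. Then there are a nonconstant polynomial $P$ and a point $p$ with $|p|=R$ such that
$$|P(p)|=\max_{|\zeta|\le R}|P|>\max_{K''}|P|.$$
The curve $X=\{P=P(p)\}$ misses $K''$ and $\{|\zeta|<R\}$. Take the frame of the family nearest to one with origin $p$ and $W$-axis in the direction of $-p$. Then $\re W\le\frac12|Z|^2+o(1)$ on $X$ in the box. Put
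$$\Phi(Z)=-\frac{\kappa_1}2|Z|^2+\frac{\kappa_2}\pi\int_E\log|Z-Z'|\,dA(Z'),$$
and let $(Z_*,W_*)$ maximize $u=h+\Phi$ on $X\cap\mathcal Q$. By (\ref{bad}) the integral is $O(\log M)$ there. Thus $u(p)\ge-O(\log M)$, while $u\le-\frac12(\kappa_1-1)|Z|^2+O(\log M)$. For large $M$ this gives $|Z_*|\le M/2$ and $h(W_*)=O(M^2)$, so (\ref{inside}) holds.

Let $t$ be the difference between $\Phi$ and its harmonic extension from $\partial D(Z_*,2\rho)$, normalized by $t(Z_*)=0$. Since $\Phi$ has bounded gradient and Laplacian, $|t|\le C\rho^2$ and $|T|\le C\rho$ on $\overline D$. Let $\tilde t$ be the harmonic extension of $t|_{\partial D}$. Define $f_j$ with $\nu$ pointing from $L$ to $W_*$, and put
$$s=\tilde t+\frac1\ell\sum_{\text{reg}}f_jG_j.$$
If $f_j>0$ and $\delta$ is small, then $\overline D(W_*,\delta)\subset D(W_j,\varrho)$, so $Y$ misses the line $Z=Z_j$. Hence $s$ has no pole on $Y$. The first and third conditions of $(*)$ are clear. By (\ref{green}), the second will follow from
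\begin{equation}\label{halo1}
f_jG_j(Z)/\ell\le u_*-u(Z,W)+o(1)
\end{equation}
for $(Z,W)\in Y$ and regular $j$ with $|Z-Z_j|<\tau$ and $f_j>0$.

To prove this, note that $\Phi$ varies by $o(1)$ on $\overline D(Z_j,\tau)$. So $X$ misses $\overline D(Z_j,\tau)\times\overline V$, where $V$ is the disc $\{h>h_j\}$ and $h_j=u_*-\Phi(Z_j)+o(1)$. The circle $\partial V$ passes within $C\rho$ of $W_*$. Let $X_W$ be the fiber of $X$ over $W$. By Hartogs' theorem the function
$$-\log\min\{\tau,\operatorname{dist}(Z_j,X_W)\}$$
is subharmonic on $D(W_j,\varrho)$. It is at most $\ell+O(1)$ there, because $X$ misses $K''$, and it equals $3\log\ell$ on $\overline V$. Therefore $G_j(Z)\le\ell\,\omega(W)+O(\log\ell)$, where $\omega$ is the harmonic measure of $\partial D(W_j,\varrho)$ in $D(W_j,\varrho)\setminus\overline V$. For $M$ large and $\delta$ small, (\ref{flux}), (\ref{inside}) and the choice of $f$ give $f_j\omega(W)\le h_j-h(W)$. This proves (\ref{halo1}).

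Finally, $\Delta t=-2\kappa_1+2\kappa_2\mathbf 1_E$. Jensen's formula and (\ref{sum}) give
$$s(Z_*)\ge\frac{\kappa_2-\kappa_1}\pi\int_D\log\frac\rho{|Z-Z_*|}\,dA-o(1)=\frac{\kappa_2-\kappa_1}2\rho^2-o(1).$$
For small $\delta$ this contradicts Step 4, and (b) is proved. Since $K''$ is compact in the interior of $K'$, that interior is not Runge.

\step6 It remains to prove (a). Let $X$ and $p$ be as in Step 2, and put $m=12k$.

We begin with a comparison. Consider a function
$$h(W)+\frac1\ell\sum m_j\log|Z-Z_j|+\phi_0(Z),\qquad0\le m_j\le2m,\quad|\nabla\phi_0|=O(\ell^2),$$
and a ball of $X$ meeting $\mathcal Q$ whose own coefficient is at least $m$. Then the function is everywhere on that ball at least $1$ less than at the companion. Indeed, passing from the ball to the companion increases its own term by at least $m/2=6k$ and decreases $h$ by at most $5k$. By (\ref{cluster}), the other terms decrease in total by at most $o(1)$.

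Now put
$$\Phi(Z)=\frac{\kappa_1}2|Z|^2+\frac{2m}\ell\sum_{\text{exc}}\log|Z-Z_j|.$$
Let $X_0$ be $X\cap\mathcal Q$ with the cylinders $\{|Z-Z_j|<\tau\}$ removed for all regular $j$. We want to maximize $u=h+\Phi$ on $X_0$.

We may assume that $\sum_j\log^+(M^{-5}/|Z_j|)\le(A+1)\ell$, since for large $M$ the exponential of this sum has mean at most $e^\ell$. Take a ball containing $p$. If it is exceptional, let $(Z',W')$ be its companion. If it is regular, use (\ref{comp}) with $a=\tau$. In both cases $(Z',W')\in X_0$, $h(W')\ge-6k$, and $|Z'-Z_j|\ge|Z_j|/(4k)$ for all exceptional $j$. With (\ref{bad}) this gives $u(Z',W')\ge-O(\log M)$. On the other hand, by (\ref{top}),
$$u\le-\tfrac12(1-\kappa_1)|Z|^2+O(\log M)\quad\text{on }X_0.$$
Hence a maximum point $(Z_*,W_*)$ of $u$ on $X_0$ satisfies (\ref{inside}).

Our next goal is to show that the exceptional points do not concentrate at $Z_*$. More precisely, for each fixed $\rho\le1$,
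\begin{equation}\label{sparse}
\frac1\ell\sum_{\text{exc}}\log^+\frac\rho{|Z_j-Z_*|}\le C\rho^2.
\end{equation}
Consider, on the part of $X\cap\mathcal Q$ over $\overline D$, the function
$$u_1=u+\frac m\ell\Big(\sum_{\text{exc}}G_j-\sum_{\text{reg}}G_j\Big).$$
Over $\partial D$ we have $u_1=u\le u_*$. The function $u_1-h$ is subharmonic, hence at most $O(M^2)$, so $u_1<u_*$ where $|W-L|\ge3L/2$. A maximum larger than $u_*$ cannot be attained on a ball either, by the comparison above, since every $Z_j\in D$ has coefficient $m$. Thus $u_1\le u_*$ by the local maximum principle. Evaluating at $(Z_*,W_*)$ and using (\ref{green}), we obtain (\ref{sparse}).

We are now ready to use Step 4. Put
$$t=\frac{\kappa_1}2|Z-Z_*|^2+\frac{2m}\ell\sum_{\text{exc},\ |Z_j-Z_*|\le2\rho}\log\frac{|Z-Z_j|}{|Z_*-Z_j|}.$$
Inequality (\ref{sparse}) with radius $4\rho$ gives $t\le C\rho^2$ on $\overline D$. With radius $2\sqrt\rho$ it shows that at most $C\rho\ell$ exceptional points lie within $\sqrt\rho$ of $Z_*$. Each exceptional point not occurring in $t$ contributes at most $C\rho/(\ell|Z_j-Z_*|)$ to $|T|$, so $|T|\le C\sqrt\rho$. Define $f_j$ with $\nu$ pointing from $W_*$ to $L$, and put
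$$s=t+\frac{\kappa_1}2\big(\rho^2-|Z-Z_*|^2\big)-\frac1\ell\sum_{\text{reg}}f_jG_j.$$
This function is subharmonic and at most $C\rho^2$.

We check the third condition of $(*)$. Over $\partial D$ we have $x+s=u-u_*\le0$. On an exceptional ball meeting $Y$ we have $u\le u_*-1$, because its companion belongs to $X_0$. At the points of $Y$ in a regular ball,
$$x+s\le2\delta+C\rho^2-\min_{\overline D(0,\varrho)}f+o(1)<0.$$

The second condition of $(*)$ is clear on $Y\cap X_0$. On the rest of $Y$ it will follow from
\begin{equation}\label{halo2}
u(Z,W)-u_*\le f_jG_j(Z)/\ell+o(1),
\end{equation}
where $j$ is regular and $|Z-Z_j|<\tau$.

To prove this, put $S=\overline D(Z_j,\tau)$. The other $Z_i$ are at distance at least $\ell^{-2}$ from $Z_j$, so $\Phi$ varies by $o(1)$ on $S$. Hence $X$ misses $\partial S\times V$, where $V=\{h>h_j\}$ and $h_j=u_*-\Phi(Z_j)+o(1)$. If $W\notin V$, then (\ref{halo2}) is immediate. Suppose that $W\in V$. Since $h_j\ge h(W_*)-C\sqrt\rho$, the circle $\partial V$ passes within $O(\delta)$ of $W_*$. Only the $j$-th ball can meet $S\times V$, so $|W-W_j|\le1$ by (\ref{proj}).

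Take $\varphi=\log|Z-Z_j|$. By Step 2, $\max(R_\varphi,-\ell)$ is subharmonic and negative on $V$, and it equals $-\ell$ off $\overline D(W_j,1)$. Therefore $\log|Z-Z_j|\le-\ell\,\omega(W)$, where $\omega$ is the harmonic measure of $\partial D(W_j,\varrho)$ in $D(W_j,\varrho)\cap V$. For $M$ large and $\delta$ small, (\ref{flux}), (\ref{inside}) and the choice of $f$ give $h(W)-h_j\le f_j\omega(W)$. This proves (\ref{halo2}).

Finally, $Z_*$ is at distance at least $\tau$ from all regular points, so (\ref{sum}) gives
$$s(Z_*)\ge\frac{\kappa_1-\kappa_2}2\rho^2-o(1).$$
For small $\delta$ this contradicts Step 4. Hence no component contains more than $k$ balls, and Theorem 1 is proved.

\section{Higher Dimensions}

We keep the notation of Steps 1 and 2 and prove Theorem 2.

\medskip
First let $\theta$ be large. Suppose that the hull of $K'$ does not contain $\{|\zeta|\le1-2r\}$. As in Step 5 we find a complex hypersurface $X$ which misses $K'$ and the open ball of radius $1-2r$, and which touches that ball at a point $p$. In a frame chosen as in Step 5, put
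$$v(Z)=\log^+\frac1{2\operatorname{dist}(1/4,X_Z)},\qquad|Z|<1/2,$$
where $X_Z\subset\C$ is the fiber over $Z$. This function is plurisubharmonic by Hartogs' theorem. It satisfies $0\le v\le\log5$, and it is at least $\log2-o(1)$ at the $Z$-coordinate of $p$. It vanishes on $\{|Z-Z_j|\le e^{-\ell}/2\}$ for every isolated point with $|W_j-1/4|\le1/4$.

Cover $\{|Z|\le0.3\}$ by grid cubes of side $a=b/\sqrt\ell$, with $b$ small. Call a cube occupied if its middle half contains such a $Z_j$. These events are independent, and their probability is as close to $1$ as we wish when $\theta$ and $N$ are large. There are at least $\ell$ cubes. By Chernoff's bound we may assume that the unoccupied ones have total volume at most $b$.

Let $\sigma$ be the Riesz measure of $v$. Its mass in $\{|Z|\le0.4\}$ is bounded by a dimensional constant. The mean of $v$ over a sphere about $Z_j$ is a convex increasing function of the logarithm of the radius, and it vanishes at radius $e^{-\ell}/2$. At radius $\sqrt{2d}\,a$ it is therefore at most $C\ell a^{2-2d}\sigma_j$, where $\sigma_j$ is the mass of the closed ball of this radius. So the integral of $v$ over an occupied cube is at most $Cb^2\sigma_j$. Summing, we get $\int_{|Z|\le0.3}v\le Cb$, with $C$ depending only on $d$. For small $b$ this contradicts the submean inequality at $p$.

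\medskip
Now let $\theta$ be small. Fix an $e^{-\ell}$-dense set of $O(e^{2d\ell})$ points $Z_0$ in the unit ball of $\C^d$. We claim that we may assume the following, with $\Gamma$ depending only on $n$. Whenever $|Z_j-Z_0|\ge\frac12e^{-\ell/2}$ for all $j$, there is a plurisubharmonic function $\phi$ on $\C^d$ such that
$$\left.\begin{array}{l}
\phi\ge-1\text{ on }\{|Z-Z_0|\le e^{-\ell}\},\\
\phi\le-2\text{ on }\{|Z-Z_j|\le e^{-\ell}\}\text{ for every }j,\\
\phi\le\Gamma+2|Z-Z_0|.
\end{array}\right\}(**)$$

This claim finishes the proof. Indeed, let $X$ and $p$ be as in Step 2. Take a companion $(Z',W')$ of a ball containing $p$, and choose $Z_0$ within $e^{-\ell}$ of $Z'$. The function $\phi+h/(12k)$ is at least $-3/2$ at the companion, and at most $-2+o(1)$ on the balls of $X$ meeting $\mathcal Q$. By (\ref{top}) it is less than $-2$ on $X\cap\partial\mathcal Q$, once $M$ is large in terms of $\Gamma$ and $k$. This contradicts the local maximum principle.

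To prove the claim, translate $Z_0$ to $0$, and choose $M'=O(M)$ with $|Z_j|\le M'$ for all $j$. Take a Whitney decomposition of $\C^d\setminus\{0\}$ into dyadic cubes $Q$, whose sides $a_Q$ satisfy $2a_Q\le|Z|\le C_da_Q$ on $Q$. We need only the cubes meeting $\{e^{-\ell}\le|Z|\le M'\}$, and there are at most $C_d\ell$ of them.

Call a dyadic subcube of $Q$ {\it admissible} if its side is at least $B\sqrt{a_Q/\ell}$, where $B\ge1$. Going from smaller cubes to larger ones, let each admissible cube adopt one of the points $Z_j$ in it that has not yet been adopted, if there is one. The number $\xi$ of points left in a cube obeys the recursion
$$\xi=(\xi_1+\dots+\xi_{4^d}-1)^+,$$
which is the one studied in \cite{CE} and \cite{DR}.

Put $e^\gamma=\Lambda\max(1,1/a_Q)$, where $\Lambda\ge2^{4^d}$. The mean number of points in a smallest admissible cube, or in $Q$ if there is none, is at most $C(M,B)\,\theta\,a_Q^d$. For such a cube $\E e^{\gamma\xi}\le2$ when $\theta$ is small in terms of $M$, $B$ and $\Lambda$. The recursion preserves this bound, since $1+e^{-\gamma}2^{4^d}\le2$. By independence and Markov's inequality we may assume, for all $Z_0$, that the points never adopted satisfy
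\begin{equation}\label{left}
\sum\big(\log\Lambda+\log^+(1/|Z_j|)\big)\le A_2\ell,
\end{equation}
where $A_2$ depends only on $n$.

Number these points by increasing modulus. Put $l_i=\log^+(1/|Z_i|)$ and define
$$m_i=\frac3\ell\Big(4+|Z_i|+\sum_{j<i}m_jl_j\Big),\qquad\phi_1=|Z|+\sum_im_i\log\frac{|Z-Z_i|}{|Z_i|}.$$
Since $l_i=0$ when $|Z_i|\ge1$, induction gives
$$5+\sum m_il_i\le5\prod(1+3l_i/\ell)\le5e^{3A_2}=:\Gamma.$$
By (\ref{left}), $\sum m_i\le1/\log(3+M')$ if $\Lambda$ is large. Hence $\phi_1$ satisfies the first and third conditions of $(**)$. For $|Z-Z_i|\le e^{-\ell}$, the $i$-th logarithm is at most $-\ell/3$. The $j$-th is at most $\log3$ if $j>i$, and at most $l_j+\log(3+M')$ if $j<i$. The definition of $m_i$ now gives $\phi_1\le-2$ there.

It remains to treat the adopted points. Let $G(Z)=\log|Z|+\frac12(1-|Z|^2)$ for $|Z|\le1$, and $G=0$ elsewhere. Then $G\le0$, $G$ is of class $C^{1,1}$ away from $0$, and its Levi form is at least $-\frac12$. Let $a_j$ be the side of the cube that adopted $Z_j$, so that $1/\ell\le a_j\le|Z_j|/2$. With $m'=2(\Gamma+2M'+4)$ put
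$$\phi=\phi_1+\frac{m'}\ell\sum_{\text{adopted}}G\Big(\frac{Z-Z_j}{a_j}\Big).$$
The added terms vanish for $|Z|\le e^{-\ell}$, and the $j$-th is at most $-m'/2$ for $|Z-Z_j|\le e^{-\ell}$. So $\phi$ satisfies all three inequalities in $(**)$.

A point $Z$ lies in the supports of a bounded number of added terms of each dyadic size, and these terms have $a_j^2\ge B^2|Z|/(2C_d\ell)$. Summing a geometric series, we see that the Levi form of their sum is at least $-Cm'/(B^2|Z|)$. The Levi form of $|Z|$ is at least $1/(4|Z|)$. Thus $\phi$ is plurisubharmonic when $B$ is large. This proves the claim and Theorem 2.

\end{document}
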